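\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{thmprime}{Theorem 1$'$}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{exm}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\de}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\RS}{\mathrm{RS}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
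\newcommand{\cW}{\mathcal W}
\newcommand{\sA}{\mathsf A}
\newcommand{\sR}{\mathsf R}
\newcommand{\sr}{\mathsf r}
\def\<{\langle}
\def\>{\rangle}

\title{Locality of the free energy at every temperature\\ for dense models on the Nishimori line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Call a sequence of Hermitian matrices flat if each of its powers is close to a multiple of the identity in an averaged entrywise sense. Flatness is a property of the left limit, that is, of weighted subgraph counts. We consider planted spin models with a phase symmetry, and prove that their free energy density converges along every bounded flat sequence of coupling matrices, at every temperature. The limit is the replica formula for unitarily invariant random matrices. The matrices need no randomness and no algebraic structure, and the replica equations may have several solutions.

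The proof rests on a structure theorem for arbitrary bounded coupling matrices: after a small perturbation, the inverse of the averaged Gibbs covariance differs from the coupling matrix by a sparse matrix. We derive it from a Ward identity in a Gaussian space of limiting fluctuations.

As applications, we determine the mutual information and the threshold for stable sparse recovery for every tight frame with vanishing coherence.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

A sequence of weighted graphs is left-convergent if its weighted homomorphism densities converge \cite{BCKL}. Montanari and Ren \cite{MR} proved that the Ising free energy density is continuous under left convergence, provided the coupling matrix has spectral width below one and rows of bounded $\ell^1$ norm. This transfers formulas from random instances to deterministic ones. They ask for extensions to dense models and beyond the spectral condition. Their method computes the free energy by running a dynamics for bounded time, and so it requires fast equilibration.

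We prove a locality theorem that needs neither sparsity nor high temperature. It concerns planted models with a phase symmetry, and left limits of the following mean-field type. We write $\tr$ for the normalized trace.

\begin{defn}\label{defn:flat}
For a Hermitian $N\times N$ matrix $Q$ and $n\ge1$, let
\[
\Delta_n(Q)=\frac1N\sum_{j,l=1}^N\big|(Q^n)_{jl}-\tr(Q^n)\delta_{jl}\big|^4 .
\]
A sequence with $0\preceq Q_N\preceq K$ is \emph{flat with law $\mu$} if its spectral distribution converges to $\mu$ and $\Delta_n(Q_N)\to0$ for every $n$.
\end{defn}

\begin{rem}
The moment $\tr(Q^n)$ is the homomorphism density of a cycle. The quantity $\Delta_n$ is a polynomial in the densities of bouquets of cycles and of four paths with common endpoints, with edges oriented because the weights are complex. Thus flatness and $\mu$ depend only on the left limit. No rate of decay is imposed on the entries.
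\end{rem}

\begin{defn}\label{defn:model}
Let $\pi$ be a probability measure on $\C$ with finite second moment $v$. Let $x_j=e^{\ii\theta_j}\sigma_j$ for $j\in[N]$, where $\sigma_j\sim\pi$ and the uniform angles $\theta_j$ are all independent. The phases are either \emph{hidden}, in which case we set $s_j=0$, or \emph{revealed}, in which case $s_j=\theta_j$. We assume that $x_j$ is not a function of $s_j$. Given $Q\succeq0$ and an independent standard complex Gaussian vector $z$, let
\[
y=Q^{1/2}x+z,\qquad h=Q^{1/2}y .
\]
The \emph{planted model} is the conditional law of $x$ given $(y,s)$, namely
\begin{equation}\label{eq:gibbs}
\frac1Z\exp\big(-\<u,Qu\>+2\operatorname{Re}\<h,u\>\big)\prod_{j=1}^N\mathbb P(x_j\in\de u_j\mid s_j).
\end{equation}
Its free energy density is $N^{-1}\E\log Z=v\tr(Q)-\cI(Q)$, where
\[
\cI(Q)=\frac1N I(x;y\mid s)
\]
is the mutual information per spin. We state our results in terms of $\cI$.
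\end{defn}

This relation between field and couplings is known as the Nishimori line. Multiplying $Q$ by a large constant lowers the temperature. Hidden phases give all rotation-invariant spin laws, such as XY spins. Revealed phases allow any spin law, at the price of $N$ random phases in the couplings.

For unitarily invariant random $Q$, the replica method predicts the limit of $\cI(Q)$ \cite{TUK,TCVS}. Simulations suggest that structured and even deterministic matrices behave like random ones \cite{TCVS,MJGD,ABKZ}, an idea that goes back to Marinari, Parisi and Ritort \cite{MPR}. The closest rigorous results are of three kinds.
\begin{enumerate}
\item[$(i)$] For random matrices, the formula was proved for independent Gaussian entries \cite{RP,BMDK}, for certain products \cite{BMMK}, and for invariant ensembles at high temperature \cite{LFSW}. See \cite{FMWW,OAI} for recent progress on invariant spin glasses. These results concern ensembles that one can average over.
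\item[$(ii)$] For deterministic or nearly deterministic matrices, universality is known for first-order algorithms \cite{DSL,WZF,GJKP} and for strongly convex estimators \cite{DSL}. The class of Dudeja, Sen and Lu \cite{DSL} is defined by a quantitative form of Definition~\ref{defn:flat}.
\item[$(iii)$] For general left-convergent sparse graphs, locality holds under a Dobrushin condition \cite{BCKL} or under the spectral condition \cite{MR}.
\end{enumerate}
The methods in $(ii)$ and $(iii)$ give access to quantities that a local or iterative algorithm can compute. Planted models have first-order transitions, beyond which message passing stays in a metastable state. Theorem~\ref{thm:main} identifies the free energy for an arbitrary deterministic flat sequence in this regime as well.

\begin{exm}[Incoherent tight frames]\label{exm:frames}
Let $P_N$ be orthogonal projections such that $\max_{j,l}|(P_N)_{jl}-\alpha\delta_{jl}|\to0$, where $\alpha\in(0,1)$. For every $\beta>0$, the sequence $\beta P_N$ is flat with law $\alpha\delta_\beta+(1-\alpha)\delta_0$. This covers all equiangular tight frames of limiting redundancy $1/\alpha$. It also covers the rows of the Fourier matrix of prime order $N\equiv1\pmod k$ indexed by the $k$th power residues. There $\alpha=1/k$, and the off-diagonal entries are at most $N^{-1/2}$ by the bound on Gauss sums.
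\end{exm}

\begin{exm}[Ising spins]\label{exm:ising}
Let $\pi$ be uniform on $\{-1,1\}$, with revealed phases. Then \eqref{eq:gibbs} is an Ising model with couplings $A_{jl}=-2\operatorname{Re}(e^{-\ii\theta_j}Q_{jl}e^{\ii\theta_l})$. For $Q=\beta P_N$ it is dense, and its spectral width is of order $\beta$.
\end{exm}

\begin{exm}[Sparse signals]\label{exm:sparse}
Let $\pi=(1-\rho)\delta_0+\rho\,\mathcal{CN}(0,1)$ with $\rho\in(0,1)$ and hidden phases. For $Q=\beta P_N$, this is compressed sensing from about $\alpha N$ deterministic measurements with noise variance $1/\beta$.
\end{exm}

\subsection*{Notation}
We usually omit the index $N$, which may run through any increasing sequence. Scalars are identified with multiples of the identity. Complex inner products are antilinear in the first argument. We write $\|\cdot\|$ for Euclidean and operator norms, and $\|\cdot\|_\HS$ for the Euclidean norm of a tensor. Positive constants $c,C$ never depend on $N$. The averaged Gibbs covariance is
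\[
E(Q)=\E\big[(x-\E[x\mid y,s])(x-\E[x\mid y,s])^*\big].
\]

\section{Statement of main results}\label{sec:main}

For $\gamma\ge0$, let $I_0(\gamma)$ and $m(\gamma)=I_0'(\gamma)>0$ be the values of $\cI$ and $E$ for a single spin with $Q=\gamma$. For a probability measure $\mu$ on $[0,K]$, define
\begin{equation}\label{eq:RS}
\Phi_\mu(\gamma)=I_0(\gamma)+\int\log\big(1+(q-\gamma)m(\gamma)\big)\,\mu(\de q),
\qquad \cI_\RS(\mu)=\min_{\gamma\ge0}\Phi_\mu(\gamma).
\end{equation}

\begin{thm}\label{thm:main}
For any model as in Definition~\ref{defn:model}, any $K<\infty$, and any sequence $0\preceq Q_N\preceq K$ that is flat with law $\mu$, we have
\[
\lim_{N\to\infty}\cI(Q_N)=\cI_\RS(\mu).
\]
\end{thm}

Equivalently, finitely many subgraph counts certify the value of the free energy.

\begin{thmprime}
Fix the model and $K,\epsilon>0$. There are $n$ and $\delta>0$ such that every matrix $0\preceq Q\preceq K$, of any size, with $\Delta_1(Q),\dots,\Delta_n(Q)\le\delta$ satisfies $|\cI(Q)-\cI_\RS(\mu_Q)|\le\epsilon$. Here $\mu_Q$ is the spectral distribution of $Q$.
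\end{thmprime}

\begin{rem}\label{rem:replica}
Put $\lambda(\gamma)=1/m(\gamma)-\gamma$ and $\psi(\gamma)=I_0(\gamma)-\log(\lambda(\gamma)+\gamma)$. Then
\[
\Phi_\mu(\gamma)=\psi(\gamma)+\int\log(\lambda(\gamma)+q)\,\mu(\de q).
\]
By Lemma~\ref{lem:basic} below, the minimum is attained at a fixed point of
\[
\mathsf g(\gamma)=\Big(\int\frac{\mu(\de q)}{\lambda(\gamma)+q}\Big)^{-1}-\lambda(\gamma).
\]
This is the state evolution map of vector approximate message passing \cite{RSF}. In terms of the $R$-transform, a fixed point satisfies $\gamma=R_\mu(-m(\gamma))$ and $\Phi_\mu(\gamma)=I_0(\gamma)+\int_0^{m(\gamma)}(R_\mu(-t)-\gamma)\,\de t$. Hence \eqref{eq:RS} is the prediction of \cite[Claim 1]{TCVS}.
\end{rem}

Theorem~\ref{thm:main} follows from a result that assumes nothing about $Q$ except a bound on its norm.

\begin{defn}
A sequence of matrices $B_N$ with bounded operator norm is \emph{sparse} if, for every $\epsilon>0$, there are $k$ and matrices $B_N'$ with at most $k$ nonzero entries in each row and column such that $\limsup_N N^{-1}\|B_N-B_N'\|_\HS^2\le\epsilon$.
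\end{defn}

\begin{thm}\label{thm:tangent}
Fix the model and $K$. There are $c,C>0$ with the following property. For every sequence $0\preceq Q_N\preceq K$ and every $\eta>0$, there is a sparse Hermitian sequence $c\preceq\Lambda_N\preceq C$ such that
\begin{equation}\label{eq:tangent}
\cI(Q')\le\cI(Q_N)+\tr\big[(\Lambda_N+Q_N)^{-1}(Q'-Q_N)\big]+\eta
\qquad\text{for all }0\preceq Q'\preceq K .
\end{equation}
\end{thm}

The matrix $(\Lambda+Q)^{-1}$ is, up to a small error, the covariance $E$ of a slightly perturbed model. The expectation-consistent approximation of Opper and Winther \cite{OW} postulates a covariance of this form with diagonal $\Lambda$. Theorem~\ref{thm:tangent} establishes an averaged version, with sparse $\Lambda$, for all bounded matrices and all temperatures.

\section{Applications}\label{sec:applications}

The proofs for this section are in Appendix~\ref{app:cor}. The Bayes risk per coordinate is $\tr E(Q)$. Replacing $Q$ by $Q+r$ adds a weak direct observation of $x$, which is the usual way to select a phase.

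\begin{cor}\label{cor:risk}
If $Q_N$ is flat with law $\mu$, then for some minimizer $\gamma_*$ of $\Phi_\mu$,
\[
\lim_{r\downarrow0}\limsup_N\tr E(Q_N+r)=\lim_{r\downarrow0}\liminf_N\tr E(Q_N+r)=\int\frac{\mu(\de q)}{\lambda(\gamma_*)+q}.
\]
If the minimizer is unique, this equals $m(\gamma_*)$.
\end{cor}

\begin{cor}[Examples \ref{exm:frames}--\ref{exm:sparse}, continued]\label{cor:frames}
For any frames as in Example~\ref{exm:frames} and any $\beta>0$,
\[
\lim_N\cI(\beta P_N)=\min_{\gamma\ge0}\Big\{I_0(\gamma)+\alpha\log\big(1+(\beta-\gamma)m(\gamma)\big)+(1-\alpha)\log\big(1-\gamma m(\gamma)\big)\Big\}.
\]
\begin{enumerate}
\item[(a)] For Ising spins and every $\alpha$, this limit tends to $\log2$ and all minimizers tend to infinity as $\beta\to\infty$. If $\alpha<\sup_\gamma\gamma m(\gamma)$, the smallest fixed point of $\mathsf g$ stays bounded.
\item[(b)] For sparse signals, the risk in Corollary~\ref{cor:risk} is $O(1/\beta)$ as $\beta\to\infty$ if $\alpha>\rho$. It is bounded away from zero if $\alpha<\rho$.
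\end{enumerate}
\end{cor}

Part (a) exhibits a regime in which state evolution, started from zero, reaches the wrong fixed point. Part (b) says that every incoherent tight frame, helped by an arbitrarily weak direct observation, attains the optimal stable recovery threshold of Wu and Verd\'u \cite{WV12}.

The planted field cannot be dropped. The reason is the crystallization phenomenon of \cite{MPR}.

\begin{prop}\label{prop:necessity}
For XY spins with $h=0$ in \eqref{eq:gibbs}, there are two flat sequences with the same law along which the values of $N^{-1}\log Z$ stay apart.
\end{prop}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof1}

In this section we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:tangent}, which is proved in Section~\ref{sec:proof2}.

\subsection{Proof outline}

Write $\cL_\Lambda(Q)=\tr\log(\Lambda+Q)$. By Theorem~\ref{thm:tangent}, the increments of $\cI$ are bounded above, to first order, by those of $\cL_\Lambda$ for some sparse $\Lambda$. We do not know $\Lambda$, and it need not be diagonal or commute with $Q$.

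For the lower bound, we move $Q$ to a sparse matrix by small linear fractional steps, each adapted to the current $\Lambda$. This is a matrix-valued form of adaptive interpolation \cite{BM}. The increments add up to a single log-determinant. The Golden--Thompson inequality and flatness then reduce the estimate to a scalar one.

The lower bound is stable under sparse perturbations of $Q$. This shows that $\Lambda$ is close to a scalar whenever $\cI$ is close to $\cI_\RS$. Gr\"onwall's inequality along a path from a scalar matrix to $Q$ then gives the upper bound.

We use two elementary lemmas, proved in Appendix~\ref{app:lemmas}. The first applies to any independent identically distributed pairs $(x_j,s_j)$ with $\E|x_j|^2=v<\infty$ and $m(0)>0$.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item[(a)] $\cI$ is concave and $\de\cI=\tr(E\,\de Q)$. The matrix $E(Q)$ is nonincreasing in $Q$, and $E(Q)\preceq(v^{-1}+Q)^{-1}$. In particular, $|\cI(Q)-\cI(Q')|\le v\tr|Q-Q'|$.
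\item[(b)] $\lambda$ is continuous, positive and nondecreasing, and $I_0(\gamma')-\log(\lambda(\gamma)+\gamma')\le\psi(\gamma)$ for all $\gamma,\gamma'\ge0$.
\item[(c)] $\cI(Q)\ge\tr I_0(Q)$ for every $Q\succeq0$.
\item[(d)] The minimum in \eqref{eq:RS} is attained at a fixed point of $\mathsf g$ in $[0,K]$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:algebra}
\begin{enumerate}
\item[(a)] Sparse sequences form a $*$-algebra. It is closed under operator norm limits that are uniform in $N$, and hence under continuous functions of Hermitian elements.
\item[(b)] Let $Q$ be flat with law $\mu$, and let $f\ge0$ be continuous. Then $f(Q)$ is flat, and $\tr(Bf(Q))=\tr(B)\int f\,\de\mu+o(1)$ for every sparse $B$.
\item[(c)] If $X\succ0$ and $X'\succeq0$ have orthonormal eigenpairs $(\alpha_k,u_k)$ and $(\alpha'_l,u'_l)$, then
\[
\tr\log(X+X')\ge\frac1N\sum_{k,l}|\<u_k,u'_l\>|^2\log(\alpha_k+\alpha'_l).
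\]
\end{enumerate}
\end{lem}

\subsection{The lower bound}

Define
\[
\cU_\mu(r)=\min_{0\le\gamma\le K+1}\Big\{\psi(\gamma)+\int\log(\lambda(\gamma)+q+r)\,\mu(\de q)\Big\},
\]
so that $\cU_\mu(0)=\cI_\RS(\mu)$. The case $B=0$ of the next proposition is the lower bound in Theorem~\ref{thm:main}.

\begin{prop}\label{prop:lower}
Let $Q$ be flat with law $\mu$, and suppose $a\preceq Q\preceq K$ with $a\ge0$. If $B$ is sparse and Hermitian with $-a\preceq B\preceq1$, then $\cI(Q+B)\ge\tr\cU_\mu(B)-o(1)$.
\end{prop}

\begin{proof}
Fix a small $\delta>0$ and let $n_*=\lceil\delta^{-3/2}\rceil$. We let $N\to\infty$ first and then $\delta\to0$. Unless stated otherwise, constants do not depend on $\delta$.

\emph{Step 1: the interpolation.} We construct matrices $Q_n$, and comparison matrices $Q_n(q)$ for $q\in[a,K]$. Start from $Q_0=Q+B$ and $Q_0(q)=q+B$. Given $Q_n$, let $\Lambda_n$ be given by Theorem~\ref{thm:tangent} with norm bound $K+1$ and $\eta=\delta^2$. Set
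\[
E_n(q)=(\Lambda_n+Q_n(q))^{-1},\qquad \bar E_n=\int E_n(q)\,\mu(\de q),
\]
\[
\cM_n(P)=\big((1-\delta)(\Lambda_n+P)^{-1}+\delta\bar E_n\big)^{-1}-\Lambda_n .
\]
Then let $Q_{n+1}=\cM_n(Q_n)$ and $Q_{n+1}(q)=\cM_n(Q_n(q))$.

The map $\cM_n$ preserves the semidefinite order. By induction, $Q_n(q)$ is increasing in $q$, and $Q_n(a)\preceq Q_n\preceq Q_n(K)$. Since $E_n(K)\preceq\bar E_n\preceq E_n(a)$, the matrix $Q_n(a)$ increases with $n$ and $Q_n(K)$ decreases. So all these matrices lie between $0$ and $K+1$. Each $Q_n(q)$ is Lipschitz in $q$ uniformly in $N$. Lemma~\ref{lem:algebra}(a) therefore shows inductively that $Q_n(q)$ and $\bar E_n$ are sparse.

With $E_P=(\Lambda_n+P)^{-1}$, we have $\cM_n(P)-P=\delta E_P^{-1}(E_P-\bar E_n)E_P^{-1}+O(\delta^2)$ in operator norm. Hence $w_n=\tr(Q_n(K)-Q_n(a))$ satisfies
\[
w_n-w_{n+1}\ge c\delta\tr\big(E_n(a)-E_n(K)\big)-C\delta^2\ge c\delta w_n-C\delta^2 ,
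\]
which gives $w_{n_*}\le C\delta$.

For $a\preceq P\preceq K$, put $P_0=P+B$ and $P_{n+1}=\cM_n(P_n)$, and define
\[
\mathsf S(P)=\sum_{n<n_*}\big[\cL_{\Lambda_n}(P_n)-\cL_{\Lambda_n}(P_{n+1})\big].
\]
By \eqref{eq:tangent} and Taylor's formula, $\cI(Q_{n+1})-\cI(Q_n)\le\cL_{\Lambda_n}(Q_{n+1})-\cL_{\Lambda_n}(Q_n)+C\delta^2$. Sum over $n$, and apply Lemma~\ref{lem:basic}(c) to $\Gamma=Q_{n_*}(a)\preceq Q_{n_*}$. This gives
\begin{equation}\label{eq:L1}
\cI(Q+B)\ge\tr I_0(\Gamma)+\mathsf S(Q)-C\sqrt\delta .
\end{equation}

\emph{Step 2: the sum is one log-determinant.} We claim that the terms of $\mathsf S(P)$ with index at least $n$ add up to $\tr\log(W_n+P_n)$ plus a quantity independent of $P$. Here $W_n$ is sparse, Hermitian and independent of $P$, and $W_n+Q_n(a)\succeq c_\delta>0$.

Let $A=(\delta\bar E_n)^{-1}$ and $W=\Lambda_n+(1-\delta)A$. The $n$th term equals $\tr\log(W+P_n)-\tr\log A$, which proves the claim for $n=n_*-1$. Suppose it holds for $n+1$. By the Woodbury identity, $W_{n+1}+P_{n+1}$ is the Schur complement of the upper left block of
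\[
\begin{pmatrix}W+P_n&\sqrt{1-\delta}\,A\\ \sqrt{1-\delta}\,A&W_{n+1}+A-\Lambda_n\end{pmatrix}.
\]
This block matrix is therefore positive definite uniformly in $N$, with determinant $\det(W+P_n)\det(W_{n+1}+P_{n+1})$. Taking the other Schur complement proves the claim with $W_n=W-(1-\delta)A(W_{n+1}+A-\Lambda_n)^{-1}A$.

Now apply Lemma~\ref{lem:algebra}(c) to the sparse matrix $X=W_0+B+a$ and to $X'=Q-a$. The measure $N^{-1}\sum|\<u_k,u'_l\>|^2\delta_{(\alpha_k,\alpha_l')}$ has mixed moments $\tr(X^pX'^{\,r})$. By Lemma~\ref{lem:algebra}(b), it is asymptotically the product of its marginals. Thus
\begin{equation}\label{eq:L2}
\mathsf S(Q)\ge\int\mathsf S(q)\,\mu(\de q)-o(1).
\end{equation}

\emph{Step 3: replacing $\Lambda_n$ by a fixed matrix.} Let $\Lambda=\lambda(\Gamma)$. Fix $n$, let $D=\Lambda-\Lambda_n$, and set $\varphi(E)=N^{-1}\log\det(1+DE)$ for $E_n(K)\preceq E\preceq E_n(a)$. Then $\cL_\Lambda(P)-\cL_{\Lambda_n}(P)=\varphi(E_P)$.

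The second derivative of $\varphi$ in direction $H$ is $-\tr(MHMH)$, where $M=D-D(D+E^{-1})^{-1}D$ is bounded and Hermitian. It is nonpositive when $H$ is semidefinite. Since $E_n(q')-E_n(q)$ is semidefinite, we obtain
\[
\varphi'(E_n(q))[E_n(q')-E_n(q)]\ge\varphi(E_n(q'))-\varphi(E_n(q)).
\]
The right side integrates to zero against $\mu\otimes\mu$. Hence
\[
\int\big[\varphi\big((1-\delta)E_n(q)+\delta\bar E_n\big)-\varphi(E_n(q))\big]\,\mu(\de q)\ge-C\delta^2 .
\]
So replacing $\Lambda_n$ by $\Lambda$ in the $n$th term of $\int\mathsf S\,\de\mu$ increases that term by at most $C\delta^2$. After these replacements the sum telescopes. Using $w_{n_*}\le C\delta$, we get
\begin{equation}\label{eq:L3}
\int\mathsf S(q)\,\mu(\de q)\ge\int\tr\log(\lambda(\Gamma)+B+q)\,\mu(\de q)-\tr\log(\lambda(\Gamma)+\Gamma)-C\sqrt\delta .
\end{equation}

\emph{Step 4: conclusion.} Equations \eqref{eq:L1}--\eqref{eq:L3} give
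\[
\cI(Q+B)\ge\tr\psi(\Gamma)+\int\tr\log(\lambda(\Gamma)+B+q)\,\mu(\de q)-C\sqrt\delta-o(1).
\]
By Lemma~\ref{lem:algebra}(c) with $X=\lambda(\Gamma)$ and $X'=B+q$, the first two terms add up to at least $\tr\cU_\mu(B)$.
\end{proof}

\subsection{The upper bound}

If $\mu=\delta_q$, then $\cI(Q)\to I_0(q)$, and $I_0(q)\le\cI_\RS(\mu)$ by Lemma~\ref{lem:basic}(b). So assume that $\mu$ is not a point mass. Let $\gamma_*\in[0,K]$ minimize $\Phi_\mu$, and put $\lambda_*=\lambda(\gamma_*)$ and $e=\int(\lambda_*+q)^{-1}\mu(\de q)$. For $t\in[0,1]$, define
\[
E_t=e+t\big((\lambda_*+Q)^{-1}-e\big),\qquad Q_t=E_t^{-1}-\lambda_* .
\]
Each $Q_t$ is flat, with some law $\mu_t$ on $[0,K]$. Moreover $Q_0$ is scalar and $Q_1=Q$. Let
\[
p(t)=\psi(\gamma_*)+\int\log(\lambda_*+q)\,\mu_t(\de q),\qquad
\mathsf d(t)=\Big(\limsup_N\cI(Q_t)-p(t)\Big)_+ .
\]
Lemma~\ref{lem:basic}(b) gives $\mathsf d(0)=0$. We must show that $\mathsf d(1)=0$. Since $\mathsf d$ is Lipschitz, it is enough to show that $\mathsf d(1-\epsilon)=0$ for each $\epsilon>0$. From now on $t\le1-\epsilon$, and constants may depend on $\epsilon$. As $e<1/\lambda_*$, we have $Q_t\succeq a$ for some $a>0$.

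We first show that $\gamma_*$ is a stable minimizer along the path. For $\gamma\in[0,K+1]$, let $d=\lambda(\gamma)-\lambda_*$. Then
\[
\Phi_{\mu_t}(\gamma)-p(t)=\psi(\gamma)-\psi(\gamma_*)+\int\log\Big(1+de+td\Big(\frac1{\lambda_*+q}-e\Big)\Big)\mu(\de q).
\]
As a function on $[0,1]$, this has zero derivative at $0$, has second derivative at most $-cd^2$, and is nonnegative at $1$. Hence it is at least $cd^2$ on $[0,1-\epsilon]$. Shifting $\mu_t$ by $r\in[-a,1]$ changes $\Phi_{\mu_t}(\gamma)$ by $er+O(|dr|+r^2)$. Minimizing over $d$ gives
\begin{equation}\label{eq:stable}
\cU_{\mu_t}(r)\ge p(t)+er-Cr^2 .
\end{equation}

Fix a step $\delta>0$. Apply Theorem~\ref{thm:tangent} to $Q_t$ with norm bound $K+1$ and $\eta=\delta^2$. Write $E=(\Lambda+Q_t)^{-1}$ and $D=\Lambda-\lambda_*$. For a small constant $\kappa>0$, Proposition~\ref{prop:lower}, \eqref{eq:stable} and \eqref{eq:tangent} yield
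\[
p(t)+\kappa e\tr D-C\kappa^2\tr D^2-o(1)\le\cI(Q_t+\kappa D)\le\cI(Q_t)+\kappa\tr(ED)+\delta^2 .
\]
Since $D$ is sparse, $e\tr D=\tr(E_tD)+o(1)$. Also $\tr((E_t-E)D)=\tr(E_tDED)\ge c\tr D^2$. Taking $\kappa$ small, independently of $\delta$, we conclude that
\begin{equation}\label{eq:Dsmall}
\tr D^2\le C(\mathsf d(t)+\delta^2)+o(1).
\end{equation}

Next, $E-E_t=-E_t(D-DED)E_t$ and $\dot Q_t=-E_t^{-1}(E_1-e)E_t^{-1}$. By Lemma~\ref{lem:algebra}(b),
\[
\tr\big((E-E_t)\dot Q_t\big)=\tr\big((D-DED)(E_1-e)\big)\le C\tr D^2+o(1).
\]
We also have $\tr(E_t\dot Q_t)\to p'(t)$. Thus \eqref{eq:tangent} with $Q'=Q_{t+\delta}$, together with \eqref{eq:Dsmall}, gives
\[
\mathsf d(t+\delta)\le(1+C\delta)\,\mathsf d(t)+C\delta^2 .
\]
Iterating and letting $\delta\to0$ shows that $\mathsf d(1-\epsilon)=0$. This proves Theorem~\ref{thm:main}.

If Theorem 1$'$ failed, we could take a counterexample for each $n$ with $\delta=1/n$. Taking direct sums of copies makes their sizes increase, and a subsequence is then flat. Since $\cI_\RS$ is weakly continuous, this would contradict Theorem~\ref{thm:main}. \qed

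\section{Proof of Theorem~\ref{thm:tangent}}\label{sec:proof2}

\subsection{Proof outline}

We write the spins as smooth functions of Gaussian variables, and reveal a little side information about those variables. As $N\to\infty$, smooth functions of the data become functions on a Gaussian space $\cH$ of fluctuation fields.

We show that the translate of such a function along a delocalized field can still be computed from the data, given slightly more side information. Translation invariance alone does not make the posterior Gaussian, because the data might reveal a field only modulo a lattice. The phase symmetry excludes this through a Ward identity, that is, the infinitesimal form of the symmetry. The resulting linear relation for $E$ says that $E^{-1}-Q$ is sparse.

\subsection{Reduction to a smooth model}

Let the circle act on $\R^3=\C\times\R$ by rotating the first factor. A \emph{smooth model} consists of a nonzero equivariant function $S\in C_c^\infty(\R^3;\C)$ and a matrix $L=\operatorname{diag}(\kappa',\kappa',\kappa'')\succ0$. Its spins and side information are
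\[
x_j=S(g_j),\qquad s_j=Lg_j+w_j',
\]
where $g_j,w_j'$ are independent standard Gaussian vectors in $\R^3$. We denote its mutual information by $\tilde\cI$. The next lemma is proved in Appendix~\ref{app:lemmas}.

\begin{lem}\label{lem:smooth}
For all $K,\eta>0$, there is a smooth model with $\E|x_j|^2\le2v$ such that $|\tilde\cI(Q)-\cI(Q)|\le\eta$ for all $N$ and all $0\preceq Q\preceq K$.
\end{lem}

We collect the data into one real vector
\[
Y=(\sqrt2\,y,s)=\Psi+w\in\R^{5N},\qquad \Psi=\sum_j\Psi_j,\qquad\Psi_j=\sA\,\iota_j\phi(g_j).
\]
Here $w=(\sqrt2z,w')$, $\phi(g_j)=(S(g_j),g_j)\in\R^5$, and $\iota_j$ embeds $\R^5$ at site $j$. The operator $\sA=\sqrt2Q^{1/2}\oplus L^{\oplus N}$ is symmetric. The vector $\xi=(g,w)$ is standard Gaussian, and $\E\phi(g_j)=0$. The circle acts orthogonally on all these spaces, with generator denoted by $\sr$, and $Y$ is an equivariant function of $\xi$.

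Let $E_r$ be the averaged posterior covariance of $x$ given $\sqrt r\,\Psi+w$, and put $E=E_1$. The matrix $E_r$ is nonincreasing in $r$.

\begin{prop}\label{prop:key}
Fix $S$. Suppose that $c\preceq Q_N\preceq C$, $c\preceq L_N\preceq C$, and
\begin{equation}\label{eq:regular}
|\tr E_r-\tr E_1|\le C|r-1|\qquad\text{for all }r>0\text{ and all }N.
\end{equation}
Then the sequence $\Lambda=E^{-1}-Q$ is sparse.
\end{prop}

The matrix $E^{-1}$ is bounded. Indeed, $E$ is at least its value for $Q=C$ and $L=C$, which is a positive scalar.

\begin{proof}[Proof of Theorem~\ref{thm:tangent}]
We may assume that $\eta$ is small. Take the model of Lemma~\ref{lem:smooth} with norm bound $K+2$, and let $\eta'>0$ be much smaller than $\eta$. Consider $\tr E$ for the parameters $(r(Q+\eta'),\sqrt rL)$. As a function of $r$, it is nonincreasing and at most $2v$. By the Hardy--Littlewood maximal inequality, there is $r_N\in[1,1+\eta']$ at which all its difference quotients are at most $C/\eta'$.

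Proposition~\ref{prop:key} then applies to $\tilde Q=r_N(Q+\eta')$ and $\sqrt{r_N}L$, so $\Lambda=E^{-1}-\tilde Q$ is sparse. The change in $L$ reveals at most $\frac32\|L\|^2\eta'$ nats per site. Thus the new model still satisfies $|\tilde\cI-\cI|\le2\eta$.

Lemma~\ref{lem:basic}(a) gives $\Lambda\succeq1/(2v)$. By monotonicity and concavity,
\[
E\succeq\tilde\cI(K+2)-\tilde\cI(K+1)\ge m(K+2)-4\eta .
\]
So $\Lambda$ is bounded independently of $\eta$. Finally, concavity gives
\[
\tilde\cI(Q')\le\tilde\cI(\tilde Q)+\tr[(\Lambda+\tilde Q)^{-1}(Q'-\tilde Q)].
\]
This implies \eqref{eq:tangent} with $5\eta$ in place of $\eta$.
\end{proof}

\subsection{The space of fluctuation fields}

For the rest of this section, we fix a nonprincipal ultrafilter, and $\lim$ means the limit in $N$ along it. We work on the ultraproduct of the probability spaces; see, for example, \cite{ES}. A tight sequence $F_N$ defines a random variable $\lim F_N$ on this space. Joint laws pass to the limit, and so do uniformly integrable expectations. Similarly, bounded sequences of vectors define elements of an ultraproduct Hilbert space. A \emph{site} is an element $j=(j_N)$ of the ultraproduct of the sets $[N]$.

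We write $H^1,H^2$ for the Gaussian Sobolev spaces of $\xi$, with derivatives measured in $\|\cdot\|_\HS$. Let $\cW_k$ be the Hilbert space of limits of $L^2$-bounded sequences in the $k$th Wiener chaos of $\xi$. By hypercontractivity, all moments of such sequences converge. For $k\ge1$, let $\cH_k$ consist of the elements of $\cW_k$ that are orthogonal to all products $FF'$ with $F\in\cW_l$, $F'\in\cW_{k-l}$ and $0<l<k$. Put $\cH=\bigoplus_{k\ge1}\cH_k$.

For $\chi=\lim\chi_N\in\cH_k$, define the vector field $X_\chi=\nabla\chi_N/k$. We extend this linearly to $\chi$ of finite degree. The rotations $U_\theta F(\xi)=F(e^{\theta\sr}\xi)$ preserve each $\cW_k$ and $\cH_k$. Their generator $\sR$ has norm at most $k$ on $\cW_k$.

Part (a) of the next lemma is a form of the decomposition of De and Servedio \cite{DS} and of Herry, Malicet and Poly \cite{HMP}. It allows us to use the Malliavin derivative $D$ \emph{with respect to $\cH$}. We write $\partial_\chi F=\<DF,\chi\>$, and $T_\chi$ for the Cameron--Martin translation by $\chi$.

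\begin{lem}\label{lem:fock}
\begin{enumerate}
\item[(a)] $\cH$ is a Gaussian Hilbert space. The space $\cW_k$ is the closed span of the Wick products of homogeneous elements of $\cH$ whose degrees add up to $k$.
\item[(b)] If $F_N$ is bounded in $H^1$, then $F=\lim F_N$ is in the domain of $D$. If $F_N$ is bounded in $H^2$ and $\chi$ has finite degree, then $\partial_\chi F=\lim\<X_\chi,\nabla F_N\>$.
\item[(c)] If $F_N$ is bounded in $H^2$, then $\sR F$ and $\sR DF$ are square integrable. For every $Z$ in the domain of $D$, we have $\E[Z\,\sR F]=\E\<DZ,\sR DF\>$.
\end{enumerate}
In $\sR DF$, the operator $\sR$ acts on the values of $DF$ in $\cH$.
\end{lem}

\begin{proof}
(a) Let $\chi_N$ have symmetric kernel $\mathsf f$ of order $k$. Its correlation with a product whose factors have kernels $\mathsf f',\mathsf f''$ of orders $l,k-l$ is $k!\<\mathsf f,\mathsf f'\otimes\mathsf f''\>$. Hence $\chi\in\cH_k$ if and only if every proper matrix flattening of $\mathsf f$ has vanishing operator norm. In that case, for $0<l<k$, the contraction of $\mathsf f$ over $l$ indices with any bounded kernel tends to zero.

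The fourth moment theorem of Nualart--Peccati and Peccati--Tudor \cite[Theorems 5.2.7 and 6.2.3]{NP} states that finitely many chaos elements, with convergent covariances and vanishing proper self-contractions, are jointly Gaussian in the limit. So $\cH$ is Gaussian.

By definition, $\cW_k$ is spanned by $\cH_k$ and the top chaos components of the products $FF'$. Each such component differs from $FF'$ by terms of lower chaos. By induction and hypercontractivity, $\bigoplus_{l\le k}\cW_l$ is the closure of the polynomials in homogeneous fields with total degree at most $k$. Orthogonalizing gives the claim.

(b) A Wick product of total degree $k$ has at most $k$ factors. So for $F\in\cW_k$,
\begin{equation}\label{eq:weights}
\E\|DF\|^2\le k\,\E F^2,\qquad \E\|\sR DF\|^2\le k^2\,\E F^2 .
\end{equation}
In both cases the contributions of different $k$ are orthogonal. If $F_N$ is bounded in $H^p$, its chaos expansion converges in $H^{p-1}$ uniformly in $N$. The limits $F^{(k)}$ of its components satisfy $\sum_kk^p\,\E(F^{(k)})^2<\infty$. This proves the first statement, and reduces the second to bounded degree.

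For homogeneous $\chi,\chi'\in\cH$, the nonconstant chaos components of $\<X_\chi,\nabla\chi'_N\>$ are contractions that are proper for at least one of the two kernels. They vanish, and so
\begin{equation}\label{eq:metric}
\lim\<X_\chi,\nabla\chi_N'\>=\E[\chi\chi'].
\end{equation}
The formula follows for polynomials in the fields by the Leibniz rule, and in bounded degree by density.

(c) For a polynomial $F=f(\chi_1,\dots,\chi_n)$, we have $\sR F=\sum_a\partial_af\cdot\sR\chi_a$. Integrate by parts in $\sR\chi_a$. The term $\sum_{a,b}\partial_a\partial_bf\,\<\chi_b,\sR\chi_a\>$ vanishes because $\sR$ is antisymmetric, and the identity remains. It extends to general $F$ by \eqref{eq:weights}.
\end{proof}

\subsection{Translates of observables}

For a site $j$, let $\cG_j\subset\cH_1$ be the span of the three coordinates of $g_j$. Let $\cH'$ be the orthogonal complement in $\cH$ of all the $\cG_j$. We write $D_j$ and $D'$ for the corresponding components of $D$. We identify a bounded sequence of vectors $a\in\R^{5N}$ with the field $\lim\<a,w\>\in\cH'$. In particular, $\Psi_j$ is a random element of a five-dimensional subspace of $\cH'$. Under this identification, $\sR a=-\sr a$.

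An \emph{observable} is a random variable $F=\lim f_N(Y)$ such that, for some $C$,
\begin{equation}\label{eq:analytic}
\sup_{N,\,u}\|\nabla^nf_N(u)\|_\HS\le C^{n+1}\sqrt{n!}\qquad\text{for all }n\ge0 .
\end{equation}
Let $\cD$ be the closed span of the observables in $L^2$. It contains each $\lim\<a,Y\>$, as one sees by using $\sin(\epsilon\<a,Y\>)/\epsilon$. Let $\cK$ be the $\sigma$-algebra generated by all $T_\chi F$, where $F$ is an observable and $\chi\in\cH'$ has finite degree. Both $\cD$ and $\cK$ are invariant under rotations.

Let $(\xi_t)_{t\ge0}$ be an Ornstein--Uhlenbeck process started at $\xi$. Let $\cF_t$ be the completed $\sigma$-algebra generated by limits of bounded functions of $Y$ and $(\xi_{t'})_{t'\ge t}$. For large $t$, it represents the data together with a very noisy copy of $\xi$.

\begin{lem}\label{lem:translate}
Each $T_\chi F$ as above is the limit of a uniformly bounded sequence that is bounded in $H^2$ and has gradients bounded in $L^4$. Moreover, $\cK\subset\cF_t$ for every $t$.
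\end{lem}

\begin{proof}
Write $X=X_\chi=(X^g,X^w)$. The derivative of $Y$ along $X$ is
\[
\mathsf v=X^w+\sum_j\sA\,\iota_j\phi'(g_j)X^g_j .
\]

\emph{Step 1: $\|\nabla\mathsf v\|\to0$ in every $L^p$.} We may assume that $\chi$ is homogeneous, of degree $k$ and with kernel $\mathsf f$. We have $\max_j\E\|X_j^g\|^2\to0$. For $k=1$ this is the definition of $\cH'$, and for $k\ge2$ it follows from the bound on flattenings. By hypercontractivity, $\E\sum_j\|X_j^g\|^4\to0$.

The matrix $\nabla X$ is symmetric. As in \cite{NPR}, the product formula gives
\[
\E\|\nabla X\|^4\le\E\|(\nabla X)^2\|_\HS^2\le C\sum_{0<l<k}\|\mathsf f\otimes_l\mathsf f\|_\HS^2\to0 .
\]
Therefore $\|\nabla\mathsf v\|\le C\|\nabla X\|+C\max_j\|X_j^g\|$ tends to zero in probability. The Hilbert--Schmidt norms of $\mathsf v$, $\nabla\mathsf v$ and $\nabla^2\mathsf v$ are bounded in every $L^p$, so the convergence holds in every $L^p$.

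We also have $\|\nabla Y\|\le C$ and $\|\nabla^2\<a,Y\>\|_\HS\le C\|a\|$. By the chain rule, $f_N(Y+\mathsf v)$ and $\<\nabla^nf_N(Y),\mathsf v^{\otimes n}\>$ are bounded in $H^2$, with gradients bounded in $L^4$.

\emph{Step 2: a formula for the translate.} By Step 1, the derivative of $\mathsf v$ along $X$ tends to zero. Lemma~\ref{lem:fock}(b) and induction give
\[
\partial_\chi^nF=\lim\<\nabla^nf_N(Y),\mathsf v^{\otimes n}\>.
\]
By \eqref{eq:metric}, $\lim\|X\|$ is a constant. Hence $|\partial_\chi^nF|\le C^{n+1}\sqrt{n!}$ almost surely. So $F$ is entire along almost every line in direction $\chi$, and
\[
T_\chi F=\sum_n\frac{\partial_\chi^nF}{n!}=\lim f_N(Y+\mathsf v).
\]

\emph{Step 3: measurability.} It remains to show that $\partial_\chi^nF$ is $\cF_t$-measurable. Write $\mathsf a=\nabla^nf_N(Y)$ and $\mathsf V=\mathsf v^{\otimes n}$, and let $\mathsf V^{(k)}$ be the chaos components of $\mathsf V$. For $t'>t$, the variable $Z_{t'}=\lim\<\mathsf a,\mathsf V(\xi_{t'})\>$ is $\cF_t$-measurable.

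Conditionally on $\xi$, the tensor $\mathsf a$ is fixed and bounded. By the Gaussian Poincar\'e inequality, the expected conditional variance of $\<\mathsf a,\mathsf V(\xi_{t'})\>$ is at most $C\,\E\|\nabla\mathsf V\|^2$. This tends to zero by Step 1. Therefore
\[
Z_{t'}=\sum_ke^{-kt'}Z^{(k)},\qquad Z^{(k)}=\lim\<\mathsf a,\mathsf V^{(k)}(\xi)\>.
\]
This power series in $e^{-t'}$ takes values in the closed subspace $L^2(\cF_t)$ on an interval. So every $Z^{(k)}$ lies in that subspace. Finally, $\E\|\nabla\mathsf V\|_\HS^2$ is bounded, so $\sum_kZ^{(k)}$ converges in $L^2$ to $\partial_\chi^nF$.
\end{proof}

For a bounded sequence $u\in\C^N$, define
\[
\ell_u=\lim\<u,x\>,\qquad M_u=\lim\E[\<u,x\>\mid Y],\qquad G_u=\ell_u-M_u .
\]
These sequences are bounded in $L^4$, and $\E[G_{u'}\overline{\ell_u}]=\<u',Eu\>$. We complexify the spaces above when needed. Call $u$ \emph{regular} if
\[
\lim\big\<u,-\partial_rE_r|_{r=1}\,u\big\><\infty,
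\qquad\text{and}\qquad
\lim\<u,(E_r-E)u\>\to0\ \text{ as }r\to1 .
\]

\begin{lem}\label{lem:regular}
If $u$ is regular, then the sequence defining $G_u$ is bounded in $H^1$. Moreover, $M_u\in\cD$ and $\E[G_u\mid\cK]=0$.
\end{lem}

\begin{proof}
The gradient of $\E[\<u,x\>\mid Y]$ in $Y$ is the conditional covariance of $\<u,x\>$ and $\Psi$. Its mean square norm is $-\partial_r\<u,E_ru\>$ at $r=1$. Since $\|\nabla Y\|\le C$, this proves the first claim.

For $r<1$, let $Y_r=\sqrt r\,Y+\sqrt{1-r}\,\zeta$, with $\zeta$ an independent standard Gaussian vector. Let $b(Y_r)$ be $\E[\<u,x\>\mid Y_r]$ truncated at level $R$, and set $f_N(Y)=\E[b(Y_r)\mid Y]$. Bessel's inequality for Hermite polynomials gives \eqref{eq:analytic}. The $L^2$ distance from $f_N(Y)$ to $\E[\<u,x\>\mid Y]$ is at most $\<u,(E_r-E)u\>^{1/2}+C/R$. Hence $M_u\in\cD$.

For $\delta>0$, let $Y'=\sqrt\delta\,\Psi+\zeta$. The side information block of $Y'$ gives $g$ up to Gaussian noise, because $L$ is invertible. The vector $Y-Y'/\sqrt\delta$ gives $w$ up to Gaussian noise. This noise is independent of $\xi$ and has covariance at most $C/\delta$. By adding independent noise and rescaling, we can thus simulate $\xi_t$ from $(Y,Y')$ for some $t=t(\delta)$. The pair $(Y,Y')$ is equivalent to one observation with $r=1+\delta$. By Lemma~\ref{lem:translate},
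\[
\E\big|\E[G_u\mid\cK]\big|^2\le\E\big|\E[G_u\mid\cF_t]\big|^2\le\lim\<u,(E-E_{1+\delta})u\>.
\]
Now let $\delta\to0$.
\end{proof}

\subsection{The Ward identity}

Let $P'$ be the orthogonal projection of $L^2$ onto $\cH'$, and let $\cP$ be the closure of $P'\cD$. For $\chi\in\cH'$, define
\[
\chi^\sharp=\chi+\sum_j\<\Psi_j,\chi\>,
\]
where the sum runs over sites. In words, in the part of $\chi$ that is linear in $w$, we replace $w$ by $w+\sum_j\Psi_j$. The summands are independent and centered, and their variances add up to at most $C\|\chi\|^2$ by Bessel's inequality. We extend the map $\chi\mapsto\chi^\sharp$ complex linearly.

\begin{lem}\label{lem:ward}
If $u$ is regular, and $\chi\in\cP$ satisfies $U_\pi\chi=-\chi$, then $\E[G_u\overline{\chi^\sharp}]=0$.
\end{lem}

\begin{proof}
Let $G$ be the real or imaginary part of $G_u$. Let $B$ be a polynomial in translates of observables. Such $B$ form an algebra of bounded functions that generates $\cK$. Derivatives along $\cH'$ are limits of differences of translates, so $D'B$ is $\cK$-measurable. By Lemmas~\ref{lem:translate} and~\ref{lem:regular}, $GB$ is in the domain of $D$, and $\E[G\mid\cK]=0$.

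\emph{Step 1: a square integrable vector.} The variable $\lim\<a,Y\>$ is $\cK$-measurable, and $\Psi=Y-w$. Integration by parts therefore gives
\[
\E[GB\lim\<a,\Psi\>]=-\E[\partial_a(GB)]=-\E[B\,\partial_aG].
\]
Take $a=\sA^{-1}\iota_jb$ with $b\in\R^5$. Bessel's inequality shows that $\sum_j\E\|\E[G\phi(g_j)\mid\cK]\|^2\le C\,\E\|DG\|^2$. Hence
\[
\Xi=\E[D'G\mid\cK]+\sum_j\E[G\Psi_j\mid\cK]
\]
is a well-defined square integrable element of $\cH'$.

\emph{Step 2: the identity.} Let $F$ be an observable. It depends on $g_j$ and $w$ only through $w+\Psi_j$. By Lemma~\ref{lem:fock}(b),
\begin{equation}\label{eq:transport}
\<b,D_jF\>=\<\sA\iota_j\phi'(g_j)b,D'F\>\qquad(b\in\R^3).
\end{equation}
Translations along $\cH'$ commute with $D$ and fix $g_j$. So \eqref{eq:transport} also holds for $\tilde F=T_\zeta F$, where $\zeta\in\cH'$ has finite degree. Take $b=\sr g_j$. Equivariance gives $\sA\iota_j\phi'(g_j)\sr g_j=\sr\Psi_j=-\sR\Psi_j$, and hence
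\[
\<\sr g_j,D_j\tilde F\>=\<\Psi_j,\sR D'\tilde F\>.
\]
The variable $\sR\tilde F$ is $\cK$-measurable, since $\cK$ is rotation invariant. Apply Lemma~\ref{lem:fock}(c), and undo the integration by parts in each $\cG_j$. We obtain
\begin{align*}
0=\E[GB\,\sR\tilde F]
&=\E\<D'(GB),\sR D'\tilde F\>+\sum_j\E\big[GB\<\sr g_j,D_j\tilde F\>\big]\\
&=\E\big[B\<\Xi,\sR D'\tilde F\>\big].
\end{align*}
In the last step, the term containing $G\,D'B$ vanishes because $\E[G\mid\cK]=0$. Put $V=\sR D'F$. As $B$ is arbitrary, for every $\zeta\in\cH'$ of finite degree we have
\begin{equation}\label{eq:ward}
\<\Xi,T_\zeta V\>=0\quad\text{almost surely}.
\end{equation}

\emph{Step 3: averaging over translations.} The variable $F$ depends on countably many fields. Choose increasing finite sets of sites $J_n$, and increasing finite-dimensional spaces $\cH'_{(n)}\subset\cH'$ of finite degree, whose union generates a $\sigma$-algebra for which $F$ is measurable. We may assume that $\cH'_{(n)}$ contains $\sA\iota_j\R^5$ for all $j\in J_n$. Let $\cH^0$ be the closed span of all these fields. Let $\mathcal T_n$ be generated by the orthogonal complement in $\cH^0$ of $\cH'_{(n)}$ and of the $\cG_j$ with $j\in J_n$. Let $Z_n$ be the standard Gaussian vector of coordinates in $\cH'_{(n)}$.

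By \eqref{eq:transport}, $F$ is a function of $\mathcal T_n$ and of $Z_n+\sum_{j\in J_n}\Psi_j$. The same is then true of $V$, say $V=\tilde V(Z_n+\sum_{j\in J_n}\Psi_j)$ with $\tilde V$ a $\mathcal T_n$-measurable function. By \eqref{eq:ward} and Fubini's theorem, almost surely $\Xi$ is orthogonal to $\tilde V(\zeta)$ for Lebesgue almost every $\zeta\in\cH'_{(n)}$. The argument of $\tilde V$ has a density and is independent of $\mathcal T_n$. Therefore
\[
\<\Xi,\E[V\mid\mathcal T_n]\>=0 .
\]
By Kolmogorov's zero-one law, $\E[V\mid\mathcal T_n]$ converges in $L^2$ to $\E V=\sR P'F$. Thus $\<\E\Xi,\sR P'F\>=0$.

Rotations of observables are observables, so $\theta\mapsto\<\E\Xi,U_\theta P'F\>$ has zero derivative. It follows that $\<\E\Xi,U_\pi\chi\>=\<\E\Xi,\chi\>$ for all $\chi\in\cP$. If $U_\pi\chi=-\chi$, both sides vanish. Since $\<\E\Xi,\chi\>=\E[G\chi^\sharp]$ for real $\chi$, the lemma follows.
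\end{proof}

\subsection{Sparsity of the inverse covariance: Proof of Proposition~\ref{prop:key}}

In the ultraproduct of the spaces $\C^N$, let $\Pi$ be the projection onto the closed span of the coordinate vectors $e_j$, and let $\Pi^\perp=1-\Pi$. Then $\Pi u=0$ if and only if $\lim\|u\|_\infty=0$. For a vector or matrix, let the superscript $\kappa$ mean that entries of modulus at most $\kappa$ are set to zero. Then $u^\kappa\to\Pi u$ as $\kappa\to0$.

\begin{lem}\label{lem:linear}
For every $u$ with $\Pi u=0$, there is a vector $b$ with $\Pi b=0$ such that
\[
\<u',E(u+\Pi Qb)-b\>=0\qquad\text{for all regular }u'.
\]
\end{lem}

\begin{proof}
The chaos kernels of $\sum_j\bar u_jS(g_j)$ are block diagonal, with blocks of norm $O(\|u\|_\infty)$. Hence $\ell_u\in\cH'$. Write $\ell_u=\chi+\varrho$, where $\chi$ is the projection of $\ell_u$ onto $\cP$. Since $\cP$ is rotation invariant, $U_\theta\chi=e^{\ii\theta}\chi$. The field $\varrho\in\cH'$ is orthogonal to $\cD$, and is independent of each $g_j$.

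Define $b=\E[x\bar\varrho]$, meaning that $\<u',b\>=\E[\ell_{u'}\bar\varrho]$ for all $u'$. Then $\Pi b=0$. Define $a=\E[z\bar\chi]$ in the same way. Linear functions of $y$ lie in $\cD$, and $z$ is independent of $x$. So
\[
0=\E[y\bar\varrho]=Q^{1/2}b-a .
\]

We now compute $\chi^\sharp$. The coordinates of $w_j'=P's_j$ lie in $\cP$ and are orthogonal to $\ell_u$, so they are orthogonal to $\chi$. The side information therefore contributes nothing. Since $U_\theta\chi=e^{\ii\theta}\chi$, the part of $\chi$ that is real linear in $z$ is $\<a,z\>$. Hence
\[
\chi^\sharp=\chi+\sum_j\<a,Q^{1/2}e_j\>x_j=\ell_{u+\Pi Qb}-\varrho .
\]
For regular $u'$ we have $M_{u'}\in\cD$, and so $\E[G_{u'}\bar\varrho]=\<u',b\>$. The claim now follows from Lemma~\ref{lem:ward}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
The matrix $\Lambda^\kappa$ has at most $\|\Lambda\|^2/\kappa^2$ nonzero entries in each row and column. Suppose $\Lambda$ is not sparse. Then we can choose the ultrafilter so that $\lim N^{-1}\|\Lambda-\Lambda^\kappa\|_\HS^2\ge c>0$ for all $\kappa>0$. Give the sites the ultraproduct of the uniform measures. By bounded convergence, $\Pi^\perp\Lambda e_j\ne0$ on a set of sites of positive measure.

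Let $\mathcal B$ be a countable family of bounded matrix sequences that contains the identity and is closed under three operations: rational complex linear combinations, left multiplication by $E$, $E^{-1}$ and $Q$, and $B\mapsto B^\kappa$ for rational $\kappa>0$. The matrix $E_r-E$ is semidefinite. So \eqref{eq:regular} gives, for $B\in\mathcal B$,
\[
\frac1N\sum_j\big|\<Be_j,(E_r-E)Be_j\>\big|\le C\|B\|^2|r-1|,
\]
and the corresponding bound on the derivative at $r=1$. By Fatou's lemma and monotonicity in $r$, for almost every site $j$ all the vectors $Be_j$ are regular. Fix such a site with $\Pi^\perp\Lambda e_j\neq0$.

Let $\mathsf H$ be the closure of $\mathcal Be_j$. It is a subspace invariant under $E$, $E^{-1}$, $Q$ and $\Pi$. By continuity, Lemma~\ref{lem:linear} holds for all $u'\in\mathsf H$. The operator $\Pi^\perp E^{-1}$ is positive and invertible on $\Pi^\perp\mathsf H$. Hence there is $u\in\Pi^\perp\mathsf H$ with
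\begin{equation}\label{eq:choice}
\Pi^\perp\big(E^{-1}u+\Lambda e_j\big)=0 .
\end{equation}
Apply Lemma~\ref{lem:linear} to this $u$, with $u'=E^{-1}(e_j+u)$. Since $\Pi b=0$, we get
\[
0=\<e_j+u,\;u+\Pi Qb-E^{-1}b\>=\|u\|^2-\<\Lambda e_j+E^{-1}u,b\>=\|u\|^2 .
\]
Thus $u=0$, and \eqref{eq:choice} gives $\Pi^\perp\Lambda e_j=0$. This is a contradiction.
\end{proof}

\section{Discussion}

Theorem~\ref{thm:main} shows that subgraph counts can determine the free energy even when state evolution converges to the wrong fixed point. It does not contain the theorem of \cite{MR}, which treats arbitrary bounded fields and general sparse limits at high temperature. Proposition~\ref{prop:necessity} shows that a restriction on the field is needed at low temperature. Two other restrictions remain, and we do not know whether they are needed.

The first is the phase symmetry. Lemma~\ref{lem:translate} holds without it. However, a translation-invariant $\sigma$-algebra may contain $\sin\chi$ without containing $\chi$, and Lemma~\ref{lem:ward} needs a continuous symmetry to rule this out. Real Ising spins with an arbitrary real flat matrix are therefore not covered.

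The second is flatness. Theorem~\ref{thm:tangent} holds for every bounded sequence, and flatness is used only in Section~\ref{sec:proof1}, to select the phase. It would be interesting to carry out this selection for general delocalized left limits, where one expects a different value of $\gamma$ for each type of vertex.

\appendix

\section{Some technical lemmas}\label{app:lemmas}

\subsection{Proof of Lemma~\ref{lem:basic}}

(a) Concavity and the gradient formula are the matrix I-MMSE relations \cite{GSV,RPD}, applied conditionally on $s$. Monotonicity of $E$ holds because increasing $Q$ amounts to adding an independent observation. The bound on $E$ is the error covariance of a linear estimator.

(b) This is the single-crossing property \cite{GWSV}. Let $\Sigma$ be the real $2\times2$ posterior covariance of one spin. Then $m'=-2\,\E\operatorname{Tr}(\Sigma^2)\le-m^2$. Hence $\lambda'\ge0$, and $\lambda(0)=1/m(0)>0$. The derivative of $I_0(\gamma')-\log(\lambda(\gamma)+\gamma')$ in $\gamma'$ is $(\lambda(\gamma')+\gamma')^{-1}-(\lambda(\gamma)+\gamma')^{-1}$. So the maximum is at $\gamma'=\gamma$.

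(c) This is in the spirit of \cite{ZF}. Along the path $t\mapsto\min(Q,t)$, we have $E\succeq m(t)$ by (a). Thus $\cI(Q)\ge\int_0^\infty m(t)\tr\mathbf 1(Q>t)\,\de t=\tr I_0(Q)$.

(d) Let $\gamma'=\mathsf g(\gamma)\in[0,K]$, $\lambda=\lambda(\gamma)$ and $d=\lambda(\gamma')-\lambda$. Jensen's inequality gives $\int\log(1+\frac d{\lambda+q})\,\mu(\de q)\le\log(1+\frac d{\lambda+\gamma'})$. Together with (b), this yields
\[
\Phi_\mu(\gamma')\le I_0(\gamma')+\int\log\frac{\lambda+q}{\lambda+\gamma'}\,\mu(\de q)\le\Phi_\mu(\gamma).
\]
So the minimum is attained in $[0,K]$. The map $\mathsf g$ is continuous, and it is nondecreasing by (b) and the Cauchy--Schwarz inequality. Its iterates from a minimizer therefore converge to a minimizing fixed point. \qed

\subsection{Proof of Lemma~\ref{lem:algebra}}

(a) We may take the approximant $B'$ to be $B$ with some entries set to zero, so that $\|B'\|\le k\|B\|$. For products, write $B_1B_2-B_1'B_2'=(B_1-B_1')B_2+B_1'(B_2-B_2')$, and choose $B_2'$ after $B_1'$. The other claims are immediate.

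(b) The norm $(N^{-1}\sum_{j,l}|M_{jl}|^4)^{1/4}$ is at most $\|M\|$. By polynomial approximation, it tends to zero for $M=f(Q)-\int f\,\de\mu$. Applying this to the powers of $f$ shows that $f(Q)$ is flat. H\"older's inequality gives $\tr(B'M)\to0$ for each approximant $B'$, and hence $\tr(BM)\to0$.

(c) Use $\log x=\int_0^\infty(e^{-t}-e^{-tx})\,\de t/t$ and the Golden--Thompson inequality $\tr e^{-t(X+X')}\le\tr(e^{-tX}e^{-tX'})$. \qed

\subsection{Proof of Lemma~\ref{lem:smooth}}

First consider independent identically distributed triples $(x_j,\hat x_j,s_j)$. Split the noise as $z=z_1+z_2$, with variances $1-\delta$ and $\delta\le1/2$. Then $Q^{1/2}x+z$ is the sum of $Q^{1/2}\hat x+z_1$ and $Q^{1/2}(x-\hat x)+z_2$. These two observations are conditionally independent given $(x,\hat x)$. By data processing and Lemma~\ref{lem:basic}(a),
\begin{equation}\label{eq:W2}
\cI_x(Q)\le\cI_{\hat x}(Q)+2\delta K\,\E|\hat x_1|^2+K\delta^{-1}\E|x_1-\hat x_1|^2 .
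\end{equation}
So $\cI$ is continuous in the spin variable in $L^2$, uniformly in $N$ and $Q$.

Write $g=(g',g'')\in\C\times\R$, and choose a measurable $\sigma$ with $\sigma(g'')\sim\pi$. Let $S_*(g)=\sigma(g'')g'/|g'|$. Approximating $\sigma$ and cutting off in $|g'|$ gives an equivariant $S\in C_c^\infty$ that is close to $S_*$ in $L^2$. Observing one coordinate of $g_j$ with coefficient $\kappa$ changes $\cI$ by at most $\kappa^2/2$. For hidden phases, take $\kappa'$ and $\kappa''$ small, and apply \eqref{eq:W2} in both directions.

For revealed phases, take $\kappa''$ small and discard that observation. The first component $s'$ of the side information gives the standard Gaussian vector $\hat g'=s'/\sqrt{1+\kappa'^2}$. The pair $(S_*(\hat g',g''),s')$ is equivalent to the model with revealed phases. Moreover,
\[
\|S(g)-S_*(\hat g',g'')\|_{L^2}\le2\|S-S_*\|_{L^2}+\operatorname{Lip}(S)\|g'-\hat g'\|_{L^2},
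\]
which is small for large $\kappa'$. Again \eqref{eq:W2} concludes the proof. \qed

\section{Proofs of the results in Section~\ref{sec:applications}}\label{app:cor}

\subsection{Proof of Corollary~\ref{cor:risk}}

By Theorem~\ref{thm:main}, the concave functions $r\mapsto\cI(Q+r)$ converge to $\cU_\mu(r)$ on $[0,1]$. Their derivatives are $\tr E(Q+r)$. So both iterated limits equal the right derivative of $\cU_\mu$ at zero. By Danskin's theorem, this derivative is $\int(\lambda(\gamma_*)+q)^{-1}\mu(\de q)$ for some minimizer $\gamma_*$. A unique minimizer is a fixed point by Lemma~\ref{lem:basic}(d), and then the integral is $m(\gamma_*)$. \qed

\subsection{Proof of Corollary~\ref{cor:frames}}

The formula is Theorem~\ref{thm:main}.

(a) The limit is at most $\log2$, while $\Phi_\mu\to\infty$ uniformly on bounded sets as $\beta\to\infty$. So the minimizers tend to infinity. Since $m$ is monotone and integrable, $\gamma m(\gamma)\to0$. Thus the lower bound $\Phi_\mu(\gamma)\ge I_0(\gamma)+\log(1-\gamma m(\gamma))$ tends to $\log2$ as $\gamma\to\infty$.

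For every $\beta$, we have $\mathsf g(\gamma)\le\alpha\lambda(\gamma)/(1-\alpha)$. This is less than $\gamma$ whenever $\alpha<\gamma m(\gamma)$, and there is then a fixed point below $\gamma$.

(b) Revealing the support shows that $I_0(\gamma)=\rho\log(1+\gamma)+O(1)$ and $m(\gamma)\ge\rho/(1+\gamma)$. Linear estimation gives $m(\gamma)\le1/(1+\gamma)$. Also $\gamma m(\gamma)\to\rho<1$, by the formula for the MMSE dimension \cite{WV11}. Hence $\lambda(\gamma)$ is of order $1+\gamma$. Uniformly in $\beta$ and $\gamma$, we get
\[
\Phi_\mu(\gamma)=(\rho-\alpha)\log(1+\gamma)+\alpha\log(1+\gamma+\beta)+O(1).
\]
If $\alpha>\rho$, every minimizer satisfies $1+\gamma_*\ge c\beta$. If $\alpha<\rho$, every minimizer satisfies $\gamma_*\le C$. The risk lies between $(1-\alpha)/\lambda(\gamma_*)$ and $1/\lambda(\gamma_*)$, which proves both claims. \qed

\subsection{Proof of Proposition~\ref{prop:necessity}}

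Let $P$ be a Haar random projection of rank $3N/4$. With high probability, it satisfies the condition of Example~\ref{exm:frames}. For fixed $u$ with unimodular entries, $\|Pu\|^2/N$ has the Beta$(3N/4,N/4)$ law. So $\mathbb P(\|Pu\|\le2\epsilon\sqrt N)\le(C\epsilon)^{3N/2}$. The torus of such $u$ has an $\epsilon\sqrt N$-net of size $(C/\epsilon)^N$. For small $\epsilon$, we can therefore fix a flat sequence with $\|Pu\|^2\ge\epsilon^2N$ on the torus. For $Q=\beta P$, we then have $N^{-1}\log Z\le-\beta\epsilon^2$.

Now remove the direction $P\mathbf 1$ from the range of $P$, and call the resulting projection $\tilde P$. This is a rank-one change, so $\tilde P$ is flat with the same law, and $\tilde P\mathbf 1=0$. For $Q=\beta\tilde P$, restrict all angles to $[-\beta^{-1/2},\beta^{-1/2}]$. This gives $N^{-1}\log Z\ge-C-\frac12\log\beta$. The two bounds are separated for large $\beta$. \qed

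\end{document}
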